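\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\pE}{\widetilde{\mathbb E}}
\title{Approximating $(1,2)$-TSP within $13/12+\eps$\\ in Sublinear Time and Semi-Streaming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eps>0$, we estimate the optimum cost of an $n$-vertex $(1,2)$-TSP instance within factor $13/12+\eps$ in $n^{2-\Omega_\eps(1)}$ time. The previous factor, due to Alipour and Nowzari, was $1.413\ldots+\eps$. In semi-streaming, we deterministically construct $(11/12-\eps)$-approximate path covers and $(13/12+\eps)$-approximate tours in $O(\eps^{-4})$ passes and $O_\eps(n)$ words. The previous constants for a bounded number of passes were $5/7$ and $9/7$. The streaming algorithm runs in polynomial time, so it also improves the bounds known without any access restriction: $6/7$ for path cover and Zhong's recent $11/10+\eps$ for $(1,2)$-TSP.

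Both algorithms reduce the input to a local relaxation on a bounded-degree subgraph, with arbitrarily small loss. We prove that the integrality ratio of this relaxation is at least $11/12-\eps$. Finally, we show that neither problem has a semi-streaming approximation scheme, even with polylogarithmically many passes and unlimited computation.
\end{abstract}

\section{Introduction}
A \emph{path cover} of a simple $n$-vertex graph $G=(V,E)$ is a spanning subgraph whose components are paths, single vertices included. The \emph{maximum path cover} (MPC) problem asks for one with the largest number $\rho(G)$ of edges. In $(1,2)$-TSP, every pair of vertices has cost one or two, and $\OPT_{12}$ is the least cost of a tour. Up to an additive one, $\OPT_{12}$ equals $2n-\rho(G_1)$, where $G_1$ consists of the cost-one pairs. We study these problems in the two models considered by Alipour and Nowzari~\cite{AN}.

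\medskip\noindent\textbf{The semi-streaming model.}
The algorithm makes passes over an arbitrarily ordered list of edges and keeps $O(n\polylog n)$ bits. It outputs a cover or a tour. A word has $O(\log n)$ bits.

\medskip\noindent\textbf{Sublinear-time computation.}
The algorithm queries the adjacency or distance matrix, runs in $o(n^2)$ time, and outputs an estimate of the optimum value.

\subsection{Notation and path-cover conversion}
Edge sets are identified with spanning subgraphs. Every path has two \emph{ends}, which coincide for a single vertex. Thus a cover $F$ has $2(n-|F|)$ ends. The \emph{excess} $\exc\Gamma$ of a multigraph is its number of edges minus its number of nodes. For a vector $y$ indexed by edges, $|y|$ is the sum of its entries and $y(v)$ is the sum over the edges at $v$. We write $\nu$ for the matching number. High probability means $1-n^{-a}$ for any prescribed constant $a$, and $\widetilde O$ hides powers of $\log n$.

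\begin{lemma}[{\cite[Lemma 1]{AN}}; see also \cite{BRRS}]\label{lem:convert}
If $s\ge0$ and $\lambda\rho(G_1)-\eta n\le s\le\rho(G_1)$, where $0\le\lambda\le1$ and $\eta\ge0$, then
\[
\OPT_{12}\le 2n-s\le(2-\lambda+\eta)\OPT_{12}+1 .
\]
Any cover of $G_1$ with $s$ edges extends to a tour of cost at most $2n-s$.
\end{lemma}

Since $\OPT_{12}\ge n$, the additive one is absorbed into $\eps$. Instances whose size is bounded in terms of $\eps$ are read in full and solved exactly.

\subsection{Our results}
\noindent\textbf{Sublinear-time value estimation.}
Theorem~\ref{thm:query} gives an upper estimate of $\OPT_{12}$ within factor $13/12+\eps=1.083\ldots+\eps$ in $n^{2-\Omega_\eps(1)}$ time. It also gives a lower estimate of $\rho(G)$ that is at least $\frac{11}{12}\rho(G)-\eps n$.

\medskip\noindent\textbf{Semi-streaming constructions.}
Theorem~\ref{thm:stream} constructs covers and tours with ratios $11/12-\eps$ and $13/12+\eps$. It is deterministic and uses $O(\eps^{-4})$ passes, $O_\eps(n)$ words, and polynomial time. Table~\ref{tab} shows that these ratios also improve the best offline bounds known to us.

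\begin{table}[htbp]
\centering\small
\caption{Guarantees for fixed accuracy, with $\eps$ terms and lower-order terms omitted.}\label{tab}
\medskip
\begin{tabular}{@{}llll@{}}
\toprule
Resources & Source & Path cover & $(1,2)$-TSP\\\midrule
$\widetilde O(n)$ time & \cite{BRRS} & $1/2$ & $3/2$\\
$n^{2-\Omega(1)}$ time & \cite{AN} & $0.586\ldots$ & $1.413\ldots$\\
$n^{2-\Omega(1)}$ time & This paper & $11/12$ & $13/12$\\\midrule
$O(1)$ passes & \cite{AFM} & $2/3$ & $4/3$\\
$O(1)$ passes & \cite{AN} & $5/7$ & $9/7$\\
$O(\log n)$ passes & \cite{AN} & $3/4$ & $5/4$\\
$O(1)$ passes & This paper & $11/12$ & $13/12$\\\midrule
Polynomial time & \cite{BK} & $6/7$ & $8/7$\\
Polynomial time & \cite{Zhong} & & $11/10$\\
Polynomial time & This paper & $11/12$ & $13/12$\\\bottomrule
\end{tabular}
\end{table}

\noindent\textbf{Limits.}
With unlimited computation, one might hope for factor $1+\eps$. For subquadratic query algorithms this is excluded by~\cite{CKK}. Theorem~\ref{thm:lower} excludes it for semi-streaming: some fixed accuracy requires $n^{1+\Omega(1/\log\log n)}/p$ bits in $p$ passes. We do not determine the optimal constants, and we do not treat the weighted problems of~\cite{AN}. Our space bound also grows much faster in $1/\eps$ than the polynomial bound obtained there.

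\medskip\noindent\textbf{Further related work.}
The closest work on the combinatorial side is Zhong's~\cite{Zhong}. It shows that the ratio of $k$-Opt tends to exactly $11/10$ as the constant $k$ grows. We take two ideas from it: moves that preserve size while increasing the overlap with a reference solution, and the use of rotations to find five vertices at each blocked end. Section~\ref{sec:stable} adapts these ideas. The gain beyond $11/10$ comes from the exchange graph of Section~\ref{sec:exchange}, which yields improvements of logarithmic size. Using small subgraphs of positive excess as improvements goes back to Berman and F\"urer~\cite{BF}.

Our relaxation is a local form of the Sherali--Adams hierarchy~\cite{SA}. Solving linear programs over a stream by updating vertex prices is standard; see~\cite{AG}. Our query algorithm relies on the induced-subgraph matching oracle of Bhattacharya, Kiss, and Saranurak~\cite{BKS} and composes its calls as they do. For general metrics, a subquadratic estimate with factor below two was recently obtained in~\cite{AB}.

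\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:gap} bounds the integrality ratio, and Section~\ref{sec:reduce} reduces arbitrary graphs to bounded degree. Sections~\ref{sec:query} and~\ref{sec:stream} implement the reduction in the two models. Section~\ref{sec:limits} proves the lower bound and lists open questions.

\section{Path cover from local distributions}\label{sec:gap}
\subsection{The relaxation}
Let $H$ be a graph. For a vertex set $U$, let $E_U$ be the set of edges meeting $U$. An \emph{$R$-local distribution} $\mu$ assigns to every connected set $U$ with $|U|\le R$ a probability distribution $\mu_U$ on subsets of $E_U$. Each $\mu_U$ must be supported on disjoint unions of paths, and $\mu_U$ must be the marginal of $\mu_{U'}$ whenever $U\subseteq U'$. The \emph{marginal vector} of $\mu$ lists the probabilities of the single edges, and $\val(\mu)$ is their sum. Local distributions are closed under mixing and under independent random deletion of edges.

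\begin{theorem}\label{thm:gap}
For all $\Delta$ and $0<\eps<1$ there are $R=R(\Delta,\eps)$ and $C$ with the following property. Let $H$ have $n\ge2$ vertices and maximum degree at most $\Delta$. Let $F$ be a path cover of $H$ that cannot be enlarged by changing edges within a connected set of at most $C\log n$ vertices. Then every $R$-local distribution $\mu$ on $H$ satisfies
\[
\rho(H)\ge|F|\ge(11/12-\eps)\val(\mu).
\]
\end{theorem}

Throughout this section, constants depend only on $\Delta$ and $\eps$, and $R$ is chosen after all of them. A function of $X\subseteq E(H)$ is \emph{local} if it depends only on the part of $X$ within constant distance of one vertex. It may depend on $H$ and $F$ in any way. A cover or graph is \emph{locally computed} if the presence and direction of each of its elements is a local function of $X$.

Expand a local function in monomials of edge indicators. Give each monomial its expectation under $\mu_U$, where $U$ is any connected set of size at most $R/2$ with $E_U$ containing the monomial's edges. For a nonconstant monomial, two such sets have a connected union, so the choice does not matter. This defines a linear functional $\pE$ on sums of local functions, which is a true expectation on each single local function. Hence $\pE$ preserves every identity that holds for all $X$. It also preserves \emph{local inequalities}, by which we mean sums of such identities and of inequalities between local functions.

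\subsection{Stable paths}\label{sec:stable}
Fix an even constant $L$, and call a path \emph{short} if it has at most $L$ vertices. Let $O=O(X)\subseteq X$ be a locally computed path cover whose paths are short and directed. We specify it in Section~\ref{sec:finish}.

A \emph{best path} on a vertex set is a Hamiltonian path of its induced subgraph of $H$ with as many $O$-edges as possible. A path $P$ of a cover is \emph{stable} if it is short, it is a best path on $V(P)$, and the ends of every best path on $V(P)$ have all their $O$-neighbors in $V(P)$. Let $b(F)$ count the paths of $F$ that are not stable.

\begin{lemma}\label{lem:moves}
For every cover $F$ there is a locally computed cover $F^*(X)$ with directed paths such that $\pE\,b(F^*)\le2n/L$ and $F^*(\varnothing)=F$. It arises from $F$ by locally computed moves, none of which decreases the size.
\end{lemma}
\begin{proof}
Direct the paths of $F$ once, independently of $X$. A short unstable path $P$ has the following move. If $P$ is not best, replace it by a best path. Otherwise replace it by a best path with an end $u$ that has an $O$-neighbor $v\notin V(P)$, and add $uv$. If $v$ already had two cover edges, at least one is outside $O$; delete it. Direct the replaced path and $uv$ to agree with the remaining edge at $v$, if there is one. The result is a cover with directed paths, at least as many edges, and more $O$-edges.

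Color $V(H)$ with constantly many colors so that vertices of equal color have distance greater than $2L+2$. A \emph{sweep} considers the colors in turn and moves each short unstable path containing a vertex of the current color. These moves involve disjoint vertex sets, so they do not interfere. Every path that is short and unstable at the start of a sweep is modified during it, and one move modifies at most two paths. The number of these paths is therefore at most twice the number of $O$-edges gained in the sweep. This is a local inequality, and so is the bound $n$ on the total gain. Thus one of the first $2L$ sweeps starts with at most $n/L$ short unstable paths under $\pE$. Stop there.

Finally, assign to each end of a path that is not short the $L/2$ nearest vertices on that path. This shows locally that there are at most $n/L$ such paths.
\end{proof}

We \emph{normalize} each stable path by replacing it, if necessary, with a best path on the same vertices that minimizes the sum of the positions of its ends along their $O$-paths. It remains stable. An end of a stable path $P$ is \emph{open} if it meets an edge of $O\setminus P$, and \emph{closed} otherwise.

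\begin{lemma}\label{lem:ends}
Let $P=x_0\cdots x_m$ be a normalized stable path.
\begin{enumerate}
\item[(i)] If $x_0$ is open, it meets exactly one edge $x_0x_\ell$ of $O\setminus P$. Moreover $2\le\ell<m$, $x_{\ell-1}x_\ell\in O$, and $x_\ell x_{\ell+1}\notin O$. Call $x_0x_\ell$ the \emph{chord}, $x_\ell x_{\ell+1}$ the \emph{stem}, and $x_0\cdots x_\ell x_0$ the \emph{end cycle}.
\item[(ii)] If both ends are open, their end cycles are vertex-disjoint.
\item[(iii)] One can mark three vertices of $P$ per open end, all distinct, so that no marked vertex is a closed end and every $O$-edge at a marked vertex is in $P$ or is a chord.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By stability, an edge of $O\setminus P$ at $x_0$ has the form $x_0x_\ell$ with $\ell\ge2$. If $\ell=m$, adding it and deleting an edge outside $O$ from the resulting cycle would improve $P$. The \emph{rotation} $P+x_0x_\ell-x_{\ell-1}x_\ell$ is a Hamiltonian path with ends $x_{\ell-1}$ and $x_m$. Hence $x_{\ell-1}x_\ell\in O$, the rotation is a best path, and $x_\ell x_{\ell+1}\notin O$. The vertices $x_0,x_\ell,x_{\ell-1}$ are consecutive on $O$, and normalization forces them to occur in this order. So the chord is the unique $O$-edge leaving $x_0$.

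(ii) Let $x_mx_{\ell'}$ be the other chord. We have $\ell'\ne\ell$, since $x_{\ell'}x_{\ell'+1}\in O$. If $\ell'<\ell$, the path
\[
x_{\ell'-1}\cdots x_0\;x_\ell\cdots x_{\ell'}\;x_m\cdots x_{\ell+1}
\]
exchanges both stems for both chords and improves $P$.

(iii) Put $u_0=x_0$ and follow $O$ forward through $v_1,u_1,v_2,u_2,\ldots$. As long as $u_i$ has a leaving $O$-edge $u_iv_{i+1}\notin P$, rotate along it. As in (i), this removes the edge $v_{i+1}u_{i+1}\in P\cap O$ and gives a best path with ends $u_{i+1}$ and $x_m$. We stop at some $u_k$, with $k\ge1$, all of whose $O$-edges are in $P$. None of $u_1,\ldots,u_k$ is an end of $P$. Mark $u_0$, $v_1$, and $u_k$.

The first two vertices meet a chord and the third does not. In view of (ii), it remains to check that the two ends cannot produce the same third vertex. If they did, both would precede it on $O$ at even distance. The later end would then be one of $u_1,\ldots,u_k$ for the earlier end, which is impossible.
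\end{proof}

\subsection{The exchange graph}\label{sec:exchange}
We now describe many exchanges at once by a multigraph. Each node costs one cover edge and each edge gains one. The main task is to discard few edges while making every subgraph feasible.

\begin{lemma}\label{lem:exchange}
Let $F$ be a locally computed cover with directed paths whose stable paths are normalized. There are locally computed multigraphs $\Gamma^+,\Gamma^-$ of maximum degree at most four with the following properties. Their nodes and edges are named by edges of $H$, and incident elements lie at bounded distance in $H$.
\begin{enumerate}
\item[(a)] For every subgraph $S$ of $\Gamma^+$ or $\Gamma^-$, some path cover of $H$ has at least $|F|+\exc S$ edges and differs from $F$ only within constant distance of $S$ and of the edges of $O$.
\item[(b)] The local inequality $\exc\Gamma^++\exc\Gamma^-\ge11|O|-12|F|-14\,b(F)$ holds.
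\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Blocks and ports.} Obtain $F^\circ$ from $F$ by adding all chords and deleting all stems. Its components are paths and the end cycles. A \emph{dumbbell} is a stable path with two open ends whose stems coincide. If there are $d$ dumbbells, then $|F^\circ|=|F|+d$.

The components of $F^\circ\cap O$, including single vertices, are \emph{blocks}. The \emph{core} of an end cycle is the block containing its chord; all other blocks are \emph{ordinary}. Edges of $O\setminus F^\circ$ are \emph{links}. Each path of $O$ is a sequence of blocks joined by links. A \emph{run} is a maximal sequence of consecutive links whose intermediate blocks are all cores.

We first define $\Gamma^+$. The paths of $F^\circ$ inherit their directions from $F$. Direct each end cycle so that its core agrees with the direction of $O$. Every block then has a \emph{tail port} at its first vertex and a \emph{head port} at its last vertex. An edge of $F^\circ\setminus O$ goes from a head to a tail. For an end cycle $Z$, let $f_Z$ be the edge of $Z$ leaving the head of its core.

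A link at a block with two or more vertices uses the port at its endpoint. At a single-vertex block we may assign the links to distinct ports as we like. Do this in order along each path of $O$, so that every run from an ordinary block to a single-vertex block has ports of the same kind at its two ends.

\emph{Cuts.} Whenever a run ends at an ordinary block and uses the tail of an ordinary block at either of its ends, \emph{cut} its last link. Since $O$ enters every core at its tail, we obtain the following property.
\begin{quote}
$(\star)$ If we leave the tail of an ordinary block and follow $O$ through uncut links, every block we reach is a core, entered at its tail.
\end{quote}

\emph{Nodes and edges.} The nodes of $\Gamma^+$ are the edges of $F^\circ\setminus O$, except that the two edges $f_Z$ of a dumbbell form a single node. Each edge of $F^\circ\setminus O$ \emph{owns} its two ports. If $Z$ is not in a dumbbell, deleting its stem vacated a port at the end of a path of $F^\circ$, and $f_Z$ owns that port too. Each uncut link with both ports owned is an edge of $\Gamma^+$ between the owners. Closed ends meet no links, so at most $2b(F)$ links use an unowned port. If $c^+$ links are cut, then
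\begin{equation}\label{eq:exc}
\exc\Gamma^+\ge|O\setminus F^\circ|-c^+-2b(F)-\bigl(|F^\circ\setminus O|-d\bigr)=|O|-|F|-c^+-2b(F).
\end{equation}
To define $\Gamma^-$, keep $F^\circ$, reverse all directions in $F^\circ$ and $O$, exchange the names head and tail at every block, and apply the same rules for $f_Z$, cuts, and owners. Then \eqref{eq:exc} holds for $\Gamma^-$ with its own cut count $c^-$. All these choices are local because stable paths and paths of $O$ are short.

\emph{Proof of (a).} Form $F_S$ from $F^\circ$ by deleting the edges represented by nodes of $S$ and adding the links that are edges of $S$. Each port carries at most one edge, so $F_S$ has maximum degree at most two. It has $|F|+\exc S+d'$ edges, where $d'$ counts the dumbbell nodes outside $S$.

We claim that every cycle $K$ of $F_S$ contains some $f_Z$. This is clear if $K$ has no link, since it is then an end cycle. Otherwise take a maximal subpath of $K$ in $F^\circ$ containing an edge outside $O$; one exists because $O$ is acyclic. The first block of this directed subpath has a link of $K$ at its tail and an edge of $K\setminus O$ at its head. If the block is a core, that edge is $f_Z$. If it is ordinary, follow $K$ out of its tail. By $(\star)$ we enter only cores, at their tails, until $K$ first leaves $O$. It does so at the head of a core, through $f_Z$. This proves the claim.

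Choose such a $Z$ for each cycle $K$. Then $f_Z$ is not a node of $S$, and $K$ contains the chord of $Z$. Suppose $Z$ is not in a dumbbell. The port vacated by its stem is empty, so it lies at the end of a path. Exchanging the chord for the stem attaches $K$ to that path at no loss. Distinct stems use distinct ports, so all these repairs can be made in succession.

A dumbbell whose node is outside $S$ is chosen by at most two cycles. For one cycle, delete its chord. For two, delete both chords and restore the stem. These repairs lose at most $d'$ edges, which proves (a).

\emph{Proof of (b).} Let $t$ count open ends. Put
\[
t'=\sum_v\bigl(2-\deg_O(v)-\text{number of closed ends at }v\bigr).
\]
Every summand is nonnegative. Counting the ends of $F$ and $O$ gives
\begin{equation}\label{eq:ends}
2(|O|-|F|)=t-t'+2b(F).
\end{equation}
Let $I$ be the number of internal vertices of blocks. A vertex marked in Lemma~\ref{lem:ends}(iii) either is internal to a block or contributes to $t'$. Hence $I\ge3t-t'$.

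Give a block $B$ weight $\omega(B)=\min\{2,|V(B)|\}$. Consider a path of $O$ with ordinary blocks $B_1,\ldots,B_j$ in order, and with $\kappa$ of its two ends in cores. We count its cuts in $\Gamma^+$ and $\Gamma^-$ together. The run from $B_{i-1}$ to $B_i$ is cut once if its end ports are of the same kind, and twice otherwise. By our choice of ports, it is cut at most $\omega(B_i)$ times. A run before $B_1$ or after $B_j$ is cut at most once. The total is therefore at most
\[
\sum_{i=1}^j\omega(B_i)-1+\kappa .
\]
This also holds for $j=0$, when nothing is cut and $\kappa=2$. The number of edges of this path is the weight of all its blocks, plus their number of internal vertices, minus one. Over all paths of $O$, the cores have total weight $2t$, and each end lying in a core contributes to $t'$. Summing gives
\[
c^++c^-\le|O|-2t-I+t'\le|O|-5t+2t'\le|O|-5(t-t').
\]
Together with \eqref{eq:exc} and \eqref{eq:ends}, this yields
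\[
\exc\Gamma^++\exc\Gamma^-\ge12(|O|-|F|)-|O|-14\,b(F).
\]
Every inequality used is a sum of inequalities concerning one vertex, one link, or one path of $O$. Hence the result is a local inequality.
\end{proof}

\subsection{Gluing local samples}
A local distribution need not come from any distribution on covers, so $\pE\exc\Gamma>0$ does not directly give an improvement. The next lemma joins many independent local samples. Each sample lowers the excess by one, and it branches enough to meet several other samples.

\begin{lemma}\label{lem:glue}
Let $\Gamma(X)$ be one of the multigraphs of Lemma~\ref{lem:exchange}, and suppose $\pE\exc\Gamma\ge\eta n$ for a constant $\eta>0$. If $R$ is large enough, there are $X\subseteq E(H)$ and a subgraph $S$ of $\Gamma(X)$ with $\exc S>0$, such that $X$ and $S$ lie within a connected set of $O(\log n)$ vertices of $H$.
\end{lemma}
\begin{proof}
\emph{Labels.} Subdivide each edge of $\Gamma(X)$ twice, naming the new nodes by that edge and an index. This makes the graph simple and preserves its excess. A subgraph of positive excess in the subdivision gives one in the original graph.

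The restriction of $X$ to a ball of some constant radius around a node determines that node's presence and its neighbors. The \emph{label} of the node is its name together with this restriction. Identify nodes with their labels, and let $\mathcal G$ be the union of the graphs $\Gamma(X)$ over all $X$. Two labels \emph{conflict} if they disagree on an edge of $H$. They \emph{touch} if they conflict or are equal. For some constant $Q$, there are at most $Qn$ labels, and each has at most $Q$ neighbors and touches at most $Q$ labels.

A conflict-free subgraph of $\mathcal G$ is contained in $\Gamma(X)$, where $X$ is the union of the edge sets recorded in its labels. It therefore suffices to find a connected conflict-free subgraph with $O(\log n)$ nodes and positive excess. We will choose constants $h,k,D$ in this order. We may assume that every ball of radius $D$ in every $\Gamma(X)$ contains at most one cycle, since otherwise that ball is the required subgraph.

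\emph{Pruning.} Fix an integer $h\ge2Q/\eta$ with $h\ge2$. A node is \emph{defective} if it has degree at most one, or lies on a nonbacktracking walk through $h$ nodes of degree two. Delete all defective nodes at once. The number of deleted edges is at most $1+1/h$ times the number of deleted nodes. Indeed, the only surplus is half an edge at each end of a maximal path of at least $h$ degree-two nodes, and it can be charged locally to the first $h$ of them.

Repeat this deletion. At most $Qn$ nodes are deleted in total, so the remaining graph $\Gamma'(X)$ always satisfies $\pE\exc\Gamma'\ge\eta n/2$. Among the first $T$ rounds, one has at most $Qn/T$ defective nodes under $\pE$, and we stop there. A \emph{dart} is an edge with a direction. Call a dart of $\Gamma'$ \emph{safe} if no defective node is within distance $D$ of it. For a dart $a$ of $\mathcal G$, let $\beta_a$ be the probability that $a$ is present and safe. Taking $T$ large in terms of $D$ gives $\sum_a\beta_a\ge\eta n/2$. There are at most $Q^2n$ darts, so
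\begin{equation}\label{eq:beta}
\sum_a\beta_a^2\ge\frac{\eta^2n}{4Q^2}.
\end{equation}

\emph{Walks.} Starting with a given dart, run the nonbacktracking random walk in $\Gamma'(X)$, and kill it if it meets a defective node. A surviving walk $p_0\cdots p_j$ has probability $\prod_{0<i<j}(\deg p_i-1)^{-1}$, which is unchanged by reversal. As in~\cite{AHL}, we also use that the transition matrix on darts has column sums at most one.

Among any $h$ consecutive nodes of a surviving walk, one has degree at least three. A graph with at most one cycle has at most two nonbacktracking walks of a given length between two given nodes. Thus, with $\theta=2^{-1/h}$, every node $z$ satisfies
\begin{equation}\label{eq:spread}
\Pr[p_j=z]\le4\theta^j\qquad(j\le D).
\end{equation}

\emph{The experiment.} At each dart of $\mathcal G$, place an independent Poisson number of \emph{seeds} with mean $D^{-7}$. Each seed independently samples $X$ from $\mu$ on a sufficiently large ball around it. If its dart is in $\Gamma'(X)$, it launches $D^4$ independent walks of length $D$ from that dart. Killed walks are discarded.

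A \emph{match} is a pair of walks $P,P'$ from different seeds with the same last dart. It is \emph{good} if
\begin{enumerate}
\item $P\cup P'$ is conflict-free;
\item among the walks from seeds other than that of $P$, only $P'$ touches $P$, and symmetrically for $P'$.
\end{enumerate}

\emph{Counting good matches.} By reversal and the consistency of $\mu$, the walks ending with a dart $a$ have intensity $D^{-3}$ times the following law: sample $X$ near $a$ and, if $a$ is present, run the killed walk backward from $a$. Since the seeds are Poisson, ordered matches at $a$ have intensity $D^{-6}$ times the law of two independent such samples $(X,P)$ and $(X',P')$. The remaining seeds form an independent copy of the experiment.

Consider the event that $a$ is safe in both samples and that $\Gamma(X)$ and $\Gamma(X')$ contain the same labels within $\mathcal G$-distance $k$ of $a$. This set of labels has at most $M$ possible values, where $M$ depends only on $Q$ and $k$. By Cauchy--Schwarz, the event has probability at least $\beta_a^2/M$. Fix $X,X'$ in this event. Both backward walks $(p_i)$ and $(p'_j)$ survive.

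If $i\le k$, then $p_i$ is a label of $\Gamma(X')$ and cannot conflict with $P'$. The same holds with the roles exchanged. By \eqref{eq:spread}, condition~1 fails with probability at most
\[
\sum_{i,j>k}4Q\,\theta^{\max\{i,j\}}\le\frac14
\]
for a suitable $k$, independent of $D$.

A walk touching $P$ uses one of at most $2(D+1)Q^2$ darts at one of $D$ times. By \eqref{eq:spread}, the seed of $P'$ is at any given dart with probability at most $4\theta^D$, independently of $P$. By the column sums, the same bound holds at every time for each other walk from this seed. These walks therefore touch $P$ with probability $O(D^6\theta^D)$. The column sums also show that the remaining seeds send an expected number of at most $D^{-3}$ walks through a given dart at a given time. They touch $P$ with probability $O(1/D)$. The same estimates hold for $P'$, so condition~2 fails with probability at most $1/4$ for large $D$.

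By \eqref{eq:beta}, the expected number of good matches is at least $cD^{-6}n$, where $c>0$ is independent of $D$. The expected number of seeds is at most $Q^2D^{-7}n$. For large $D$, some outcome therefore has at least $\delta n$ more good matches than seeds, for a constant $\delta>0$.

\emph{Forming the subgraph.} Keep only the walks in good matches. Their union is conflict-free, because walks from one seed share a sample. The walks of each seed form a connected graph. Graphs of different seeds overlap only in the nonempty intersections $P\cap P'$ of good matches. These intersections are pairwise disjoint, and each belongs to exactly two seeds.

Choose a spanning forest of each intersection. For each seed, extend the forests of its intersections to a spanning tree of its graph. Each tree has excess $-1$, and each forest has excess at most $-1$ and is counted in two trees. Hence the union of the trees has excess at least $\delta n$.

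It remains to find a small subgraph of this union, as in~\cite{BF}. Prune it with a new value $h>Q/\delta$ until no node is defective. The remainder has positive excess and at most $Qn$ nodes, and walks in it are never killed. Thus the analogue of \eqref{eq:spread} fails for some $j=O(\log n)$, so a ball of radius $j$ contains two cycles. Two non-tree edges of a breadth-first search tree of this ball, with the tree paths from their endpoints to the root, form the required subgraph.
\end{proof}

\subsection{Approximation guarantee}\label{sec:finish}
\begin{proof}[Proof of Theorem~\ref{thm:gap}]
We may assume that $H$ has no isolated vertices. No single edge can be added to $F$, so $n\le2(\Delta+1)|F|$. Choose an even $L\ge10(\Delta+1)/\eps$ with $2(1-\eps/4)^{L/2}\le\eps/4$.

Let $Y$ contain each edge independently with probability $1-\eps/4$. Let $O(X)$ consist of those components of $X\cap Y$ that are short paths, directed according to a fixed order on their ends. Under $\mu$, an edge of $X\cap Y$ is missing from $O$ only if the next $L/2$ edges of $X$ on one of its sides all lie in $Y$. We can therefore fix $Y$ with $\pE|O|\ge(1-\eps/2)\val(\mu)$.

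Take $F^*(X)$ from Lemma~\ref{lem:moves} and normalize it. By locality, it differs from $F$ only within constant distance of $X$. If a move increased the size for some $X$, the same move would occur for the restriction of $X$ to a ball of constant radius. This contradicts the hypothesis on $F$ when $C$ is large. Thus $|F^*(X)|=|F|$ for every $X$.

Apply Lemma~\ref{lem:exchange} to $F^*$. If $\pE\exc\Gamma^+$ or $\pE\exc\Gamma^-$ were at least $n/L$, Lemmas~\ref{lem:glue} and~\ref{lem:exchange}(a) would enlarge $F$ within a connected set of $O(\log n)$ vertices. This is again excluded for large $C$. Lemma~\ref{lem:exchange}(b) now gives
\[
11(1-\eps/2)\val(\mu)\le12|F|+30n/L\le12(1+\eps/2)|F|,
\]
and the theorem follows.
\end{proof}

\section{Reduction to bounded degree}\label{sec:reduce}
We next find a bounded-degree subgraph of $G$ with a local distribution of value nearly $\rho(G)$. The relaxation is solved on a known base graph. Other edges are added only when they close no short cycle, so they interact with the base graph through degree constraints alone.

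\subsection{Computing and extending local distributions}
\begin{lemma}\label{lem:solve}
Fix $\Delta,R,\eps$. Let $B$ have maximum degree at most $\Delta$ and edge weights $w\in[0,1]^{E(B)}$. There is an $R$-local distribution on $B$ whose marginal vector $x$ vanishes wherever $w$ does and satisfies $w\cdot x\ge w(P)-\eps\rho(B)$ for every path cover $P$ of $B$. Each $x_e$ is computed by $O(1)$ arithmetic operations from a ball of constant radius around $e$.
\end{lemma}
\begin{proof}
Put $m=|E(B)|$. For each connected $U$ with $|U|\le R$ and each $J\subseteq E_U$, use a variable $y_J\in[0,1]$, shared between different sets $U$. Fix $y_\varnothing=1$, and fix $y_J=0$ unless $J$ is a disjoint union of paths. The numbers
\[
p_{U,J}=\sum_{J\subseteq J'\subseteq E_U}(-1)^{|J'\setminus J|}y_{J'}
\]
define consistent signed measures of total mass one, supported on disjoint unions of paths, with edge marginals $y_e$. For a large constant $M$, consider the concave function
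\[
g(y)=\sum_e w_ey_e-M\sum_{U,J}\min\{0,p_{U,J}\}^2 .
\]
There are $O(m)$ variables. Each occurs in $O(1)$ terms and each term has $O(1)$ variables, so $\nabla g$ is $O(M)$-Lipschitz. Projected gradient ascent has error $O(Mm/k)$ after $k$ steps~\cite[Theorem 3.1]{BT}, and each step is local. Take $k=M^2$. Since $\max g\ge w(P)\ge0$, we obtain
\[
\sum_ew_ey_e\ge w(P)-O(m/M),\qquad\sum_{U,J}\min\{0,p_{U,J}\}^2=O(m/M).
\]

Only $O(m/\sqrt M)$ sets $U$ have some $p_{U,J}<-M^{-1/4}$. Delete all their edges $E_U$, by setting $y_J=0$ whenever $J$ contains such an edge. This replaces each signed measure by its image under the deletion, so now every $p_{U,J}\ge-O(M^{-1/4})$.

Consider also the distribution that takes a uniform edge subset and keeps its path components. It gives every disjoint union of paths in $E_U$ at least a constant probability. Mixing it in with weight $\lambda=O(M^{-1/4})$ makes all measures nonnegative. Independent deletions then reduce the marginals to $x_e=(1-\lambda)y_e$ where $w_e>0$, and to zero elsewhere. The total loss is $O(mM^{-1/4})$. Since $m\le2\Delta\rho(B)$, a large $M$ suffices.
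\end{proof}

\begin{lemma}\label{lem:extend}
Let $H$ be the edge-disjoint union of $B$ and $A$, where no cycle of length at most $2R$ contains an edge of $A$. Suppose that $y$ restricted to $B$ is the marginal vector of an $R$-local distribution $\mu$ on $B$, that $0\le y_e\le\eps$ on $A$, and that $y(v)\le2-2\eps$ for all $v$. Then $y$ is the marginal vector of an $R$-local distribution on $H$.
\end{lemma}
\begin{proof}
Let $c_v$ be two minus the degree of $v$ in a sample of $\mu$. Its mean $\bar c_v$ is at least $2\eps$ plus the total $y$-value of the $A$-edges at $v$. For these edges, the numbers $c_vy_e/\bar c_v$ are at most one and sum to at most the integer $c_v$. They are therefore the inclusion probabilities of a random set of at most $c_v$ edges. Fix such a rule for each $v$ and each value of $c_v$.

If $U$ is connected in $B$ and $|U|\le R$, no edge of $A$ has both endpoints in $U$. Sample from $\mu_U$ and apply the rules independently at the vertices of $U$. These distributions are consistent, and each incident edge $e\in A$ has probability $y_e$.

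Now let $U$ be connected in $H$ with $|U|\le R$. Every cycle in $E_U$ has length at most $2R$, so its $A$-edges are bridges. They join the components of $B[U]$ in a tree. Sample one component, and then sample each further component conditionally on the state of the edge joining it to its parent. Both sides give this edge the same probability, so the resulting law does not depend on the root. It is supported on disjoint unions of paths. A connected subset of $U$ meets a subtree of components, each in a set that is connected in $B$. Rooting inside that subtree proves consistency.
\end{proof}

\subsection{The reduction and its guarantee}
Assume that $1/\eps$ is an integer greater than eight. For the analysis, fix a maximum path cover $O$ of $G$. Each round of Algorithm~\ref{alg} adds a matching $N$ of $G$ to the current graph $H_j$. Call an edge of $O$ \emph{pending} if its current weight is at least $2\eps$, it meets no edge of $N$, and its endpoints have distance at least $2R_j$ in $H_j\cup N$. For an error parameter $\zeta\ge0$, we require:
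\begin{enumerate}
\item[(M1)] Every edge of $N$ is outside $H_j$, has weight at least $\eps$, and lies on no cycle of length at most $2R_j$ in $H_j\cup N$.
\item[(M2)] At most $\zeta$ edges are pending.
\end{enumerate}

\begin{algorithm}[htbp]
\caption{Reduction to bounded degree}\label{alg}
\begin{algorithmic}[1]
\State $W\gets4/\eps$; $\gamma\gets\eps/(W+2)$; $T\gets1/(\gamma\eps)$; $B_1\gets\varnothing$; $\Delta_1\gets0$.
\For{stage $j=1,\ldots,1/\eps$}
 \State $R_j\gets R(\Delta_j+T,\eps)$; $H_j\gets B_j$; $q_v\gets0$ for all $v$.
 \For{round $t=1,\ldots,T$}
  \State Define weights $w_{uv}=1-\gamma q_u-\gamma q_v$.
  \State Compute $x$ by Lemma~\ref{lem:solve} on $B_j$, with parameter $R_j$ and weights $\max\{w,0\}$.
  \State Find a matching $N$ satisfying (M1) and (M2); $H_j\gets H_j\cup N$.
  \State $y^t\gets x+W\mathbf 1_N$; $q_v\gets\max\{0,q_v+y^t(v)-2\}$ for all $v$.
 \EndFor
 \State $y\gets\frac1{(1+3\eps)T}\sum_ty^t$; $s_j\gets|y|$.
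 \State $B_{j+1}\gets\{uv\in E:\operatorname{dist}_{H_j}(u,v)<2R_j\}$; $\Delta_{j+1}\gets(\Delta_j+T)^{2R_j}$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:reduce}
Each graph $H_j$ has maximum degree at most $\Delta_j+T$ and an $R_j$-local distribution of value $s_j$. Moreover, $\max_js_j\ge(1-8\eps)\rho(G)-\zeta$.
\end{theorem}
\begin{proof}
\emph{Feasibility.} The graph $B_j$ has maximum degree at most $\Delta_j$, and $T$ matchings are added to it. We always have $y^t(v)\le W+2$, and $y^t(v)=0$ when $q_v\ge1/\gamma$. Hence $q_v\le1/\gamma+W\le2/\gamma$ throughout. It follows that $\sum_t(y^t(v)-2)\le2/\gamma=2\eps T$, so $y(v)\le2-2\eps$. An edge outside $B_j$ is used in at most one round, and thus has $y_e\le W/T\le\eps$. By (M1), it lies on no cycle of length at most $2R_j$. Lemma~\ref{lem:extend} applies.

\emph{Choice of stage.} The graphs $B_j$ are nested. For some $j$, the cover $O'=O\setminus(B_{j+1}\setminus B_j)$ therefore has at least $(1-\eps)\rho(G)$ edges. Throughout stage $j$, the endpoints of every edge of $O'\setminus B_j$ have distance at least $2R_j$.

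\emph{One round.} At most $4|N|$ edges of $O'$ meet $N$, and all weights are at most one. By (M1) and (M2),
\[
w(O'\setminus B_j)\le4|N|+2\eps\rho(G)+\zeta\le Ww(N)+2\eps\rho(G)+\zeta .
\]
Lemma~\ref{lem:solve} applied to $O'\cap B_j$ gives $w\cdot y^t\ge w(O')-3\eps\rho(G)-\zeta$. Substituting the weights and using $\deg_{O'}(v)\le2$, we obtain
\begin{equation}\label{eq:round}
|y^t|\ge(1-4\eps)\rho(G)-\zeta+\gamma\sum_vq_v\bigl(y^t(v)-2\bigr),
\end{equation}
where $q$ is taken before the update.

\emph{Summing the rounds.} Put $\phi(q)=q^2+4q$. For $q\ge0$ and $0\le d\le W+2$,
\[
\phi(\max\{0,q+d-2\})-\phi(q)\le2q(d-2)+(W+2)d .
\]
Indeed, the left side equals $2q(d-2)+d^2-4$ if $q+d\ge2$, and is at most $-4q$ otherwise. Summing over vertices and rounds shows that the last terms of \eqref{eq:round} total at least $-\eps\sum_t|y^t|$. Hence $(1+\eps)(1+3\eps)s_j\ge(1-4\eps)\rho(G)-\zeta$, which implies the bound.
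\end{proof}

\section{Sublinear-time path-cover and TSP estimation}\label{sec:query}
In the query model, the graphs $H_j$ are represented by oracles. We use the following result.

\begin{theorem}[{\cite[Theorem 4.1]{BKS}}]\label{thm:bks}
Fix $\delta,\xi>0$. Suppose an $n$-vertex graph $G$ is given by adjacency queries, and membership in $A\subseteq V$ can be tested in time $t_A$. There is an algorithm with running time $\widetilde O((t_A+n)(n^{1-\xi}+n^{4\xi}))$ that either reports failure or constructs an oracle for a matching of $G[A]$ with at least $\delta^5n/10^8$ edges. The oracle returns the mate of a vertex, if any, in worst-case time $\widetilde O((t_A+n)n^{4\xi})$. If $\nu(G[A])\ge\delta n$, the algorithm does not report failure. These guarantees hold with high probability.
\end{theorem}

\begin{theorem}\label{thm:query}
For every fixed $\eps>0$, there are query algorithms with running time $n^{2-\Omega_\eps(1)}$ that, with high probability, return numbers $s$ and $\widehat T$ satisfying
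\[
\tfrac{11}{12}\rho(G)-\eps n\le s\le\rho(G),\qquad
\OPT_{12}\le\widehat T\le\bigl(\tfrac{13}{12}+\eps\bigr)\OPT_{12}.
\]
\end{theorem}
\begin{proof}
We implement Algorithm~\ref{alg} with $\zeta=\eps n$. All degrees, radii, and iteration counts are constants. Thus an adjacency list in $B_j$ or $H_j$, or a value $q_v$ or $y^t(v)$, is computed by constantly many adjacency queries and calls to earlier matching oracles.

\emph{Finding $N$.} Build $N$ in a constant number of trials. Let $b$ bound the size of balls of radius $2R_j$ in $H_j\cup N$. In each trial, independently mark every vertex \emph{left} with probability $p=1/(8b)$, \emph{right} with probability $p$, and otherwise not at all. Choose $\tau$ uniformly from $\{0,\eps,\ldots,1-\eps\}$. A marked vertex $v$ is a \emph{candidate} if
\begin{itemize}
\item it is unmatched in $N$;
\item no other marked vertex is at distance less than $2R_j$ from it in $H_j\cup N$;
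\item $\gamma q_v\le\tau$ if it is left, and $\gamma q_v\le1-\eps-\tau$ if it is right.
\end{itemize}
Apply Theorem~\ref{thm:bks} to the bipartite double cover of $G$. The set $A$ consists of the left copies of left candidates and the right copies of right candidates. Add the returned matching to $N$. Its edges have weight at least $\eps$. Any cycle through one of them contains an old path between two distinct candidates, and so is longer than $2R_j$. Thus (M1) holds.

A pending edge joins a left and a right candidate with probability at least $\eps p^2/2$. Suppose more than $\eps n$ edges are pending. They belong to a path cover, so with constant probability $A$ contains a matching of size $\Omega_\eps(n)$. For a suitable constant $\delta$, the trial then adds $\Omega_\eps(n)$ edges. Since $|N|\le n/2$ and the pending set only shrinks, constantly many trials per round ensure (M2) in all rounds with probability at least $0.9$.

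\emph{Running time.} Let $K=O_\eps(1)$ be the total number of trials, and put $\alpha_i=9^{i-1-K}/2$. Use $\xi=2\alpha_i$ in trial $i$. Inductively, its membership test takes time $\widetilde O(n^{1+\alpha_i})$. Its preprocessing then takes $\widetilde O(n^{2-\alpha_i}+n^{1+9\alpha_i})$, and its oracle takes $\widetilde O(n^{1+\alpha_{i+1}})$ per call. The total is $\widetilde O(n^{2-\alpha_1})$, and each final value $y(v)$ is available in time $\widetilde O(n^{3/2})$.

\emph{The estimate.} We have $s_j=\frac12\sum_vy(v)$ with $0\le y(v)\le2$. Sampling $O_\eps(\log n)$ vertices gives, with high probability, a nonnegative $\hat s$ with $\max_js_j-\eps n\le\hat s\le\max_js_j$. Return $s=(11/12-\eps)\hat s$. Theorems~\ref{thm:gap} and~\ref{thm:reduce} give
\[
\tfrac{11}{12}\rho(G)-11\eps n\le s\le\rho(G).
\]
Rescale $\eps$ and take the median of $O(\log n)$ independent runs. For TSP, run the algorithm on $G_1$ and apply Lemma~\ref{lem:convert} to $\widehat T=2n-s$.
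\end{proof}

\section{Semi-streaming implementation and guarantees}\label{sec:stream}
\begin{theorem}\label{thm:stream}
For every fixed $\eps>0$, a $(11/12-\eps)$-approximate path cover and a $(13/12+\eps)$-approximate $(1,2)$-TSP tour can be computed deterministically in $O(\eps^{-4})$ passes, $O_\eps(n)$ words, and $n^{O_\eps(1)}$ time.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg}, storing its bounded-degree graphs. All its local values come from a finite set of rationals depending only on $\eps$. Find each $N$ in one pass. Accept an edge if it has weight at least $\eps$, meets no edge of $N$, and its endpoints have distance at least $2R_j$ in the current $H_j\cup N$. Distances only decrease, so (M1) and (M2) hold with $\zeta=0$. One further pass per stage collects $B_{j+1}$. There are $(T+1)/\eps=O(\eps^{-4})$ passes.

In each stored $H_j$, start from the empty cover and enlarge it until the hypothesis of Theorem~\ref{thm:gap} holds. A bounded-degree graph has polynomially many connected sets of $O(\log n)$ vertices, and each spans polynomially many edge subsets. This search takes polynomial time and linear space. By Theorems~\ref{thm:gap} and~\ref{thm:reduce}, the largest resulting cover has at least $(11/12-\eps)(1-8\eps)\rho(G)$ edges. Rescale $\eps$, and use Lemma~\ref{lem:convert} to obtain the tour.
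\end{proof}

\section{Algorithmic limits and open questions}\label{sec:limits}
\subsection{No semi-streaming approximation scheme}
Theorem~\ref{thm:reduce} loses almost nothing for the relaxation. We show that no semi-streaming algorithm can do the same for $\rho$ itself. Graphs with many induced matchings were used for one-pass matching lower bounds in~\cite{GKK}. We add a probabilistically checkable proof that forces a good cover to commit to one induced matching.

\begin{theorem}\label{thm:lower}
There are absolute constants $\eps_0,c>0$ such that the following holds for infinitely many $n$. Every randomized $p$-pass algorithm that estimates $\rho(G)$, or $\OPT_{12}$, within factor $1+\eps_0$ with probability at least $2/3$ uses at least $n^{1+c/\log\log n}/p$ bits.
\end{theorem}

We use four known results.
\begin{enumerate}
\item[(A)] For infinitely many $N_0$, some bipartite graph with $N_0$ vertices per side is the edge-disjoint union of $t=N_0^{\Omega(1/\log\log N_0)}$ induced matchings of a common size $\Omega(N_0)$~\cite{FLN}.
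\item[(B)] Some binary codes of constant rate and constant relative distance have encoding circuits of linear size~\cite{Spielman}.
\item[(C)] For every $\delta>0$ there is $\delta'>0$ as follows. Each circuit of size $s$ has a 3-CNF formula with $s\polylog s$ clauses, on its inputs and auxiliary variables, such that accepted inputs extend to satisfying assignments. Any assignment violating less than a $\delta'$ fraction of the clauses has its input part within relative distance $\delta$ of an accepted input~\cite{BS,Dinur}.
\item[(D)] Deciding whether two $\ell$-bit strings have a common one requires $\Omega(\ell)$ bits of randomized communication~\cite{KS}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{Inputs.} Take $N_0^2$ disjoint copies of the graph in (A). The union has $N=N_0^3$ vertices per side and induced matchings $M_1,\ldots,M_t$ of size $\Omega(N)$. Use (B), appending to each codeword its complement, to encode $\alpha\in\{0,1\}^k$ as a subset $M_i(\alpha)\subseteq M_i$. Here $k=\Omega(N)$, and $|M_i(\alpha)\setminus M_i(\alpha')|=\Omega(N)$ for $\alpha\ne\alpha'$. Alice holds $k$-bit strings $a_1,\ldots,a_t$ and Bob holds $b_1,\ldots,b_t$. They must decide whether some $a_i$ and $b_i$ have a common one. Put $J_A=\bigcup_iM_i(a_i)$ and $J_B=\bigcup_iM_i(b_i)$.

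\emph{Clauses.} Consider a circuit whose input consists of $i,\alpha,\beta$, two sets $D_A,D_B$ of left vertices, and a set $S$ of right vertices. It accepts if $\alpha$ and $\beta$ have a common one, $S$ is the set of right endpoints of $M_i$, and $D_A,D_B$ are the sets of left endpoints of $M_i(\alpha),M_i(\beta)$. Size $N\polylog N$ suffices. In each copy, a permutation network sends the code bits to their vertices, and all copies read their switch settings from one table of $O(tN_0\log N_0)$ bits. Apply (C) with a small constant $\delta$. Repeating the formula if necessary, we obtain $m$ clauses with $N\le m\le N\polylog N$.

Regard each occurrence of a literal as a \emph{slot}. For each right vertex $v$, create a new slot with literal ``$v\in S$''. For each left vertex $u$, add a clause with a private slot ``$u\notin D_A$'' and the shared slots of the $J_A$-neighbors of $u$. Do the same for Bob with new slots. Take $\lceil m/N\rceil$ copies of these additional slots and clauses. An assignment \emph{serves} a set of clauses if they can be given distinct true slots belonging to them.

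If some $a_i$ and $b_i$ have a common one, the input with $\alpha=a_i$ and $\beta=b_i$ extends to an assignment serving all clauses. Conversely, suppose an assignment serves all but $\eps_1m$ clauses, for a small constant $\eps_1$. By (C), its input part is $\delta$-close to an accepted input, with first entries $i,\alpha,\beta$. In some copy, at most $\eps_1N$ additional clauses are unserved. Since the slots used are distinct, all but $O((\delta+\eps_1)N)$ left endpoints of $M_i(\alpha)$ have a $J_A$-neighbor among the right endpoints of $M_i$. As $M_i$ is induced, this gives
\[
|M_i(\alpha)\setminus M_i(a_i)|=O((\delta+\eps_1)N).
\]
Hence $\alpha=a_i$. Likewise $\beta=b_i$, so $a_i$ and $b_i$ have a common one.

Next apply the expander replacement of~\cite{PY}. Give each slot its own copy of its variable, and impose equality along a constant-degree expander on the copies, using clauses with private slots. If $j$ equalities fail, only $O(j)$ copies differ from their majority values, and the slot of each serves at most one original clause. Thus the gap remains $\Omega(m)$, and every variable now has $O(1)$ slots.

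\emph{The graph.} We use the textbook reduction to directed Hamiltonian path~\cite{Sipser}. A variable with $r$ slots is a \emph{row}: a path $z_0u_1u_1'z_1\cdots u_ru_r'z_r$ with arcs in both directions. The rows are placed in series between junction vertices. The junction before a row has arcs to $z_0$ and $z_r$, and these two vertices have arcs to the junction after it. A positive slot has exit $u_h$ and entry $u_h'$; a negative slot has exit $u_h'$ and entry $u_h$. Each clause is a vertex with an arc from the exit, and an arc to the entry, of each of its slots. An assignment serving all clauses gives a Hamiltonian path, which traverses true rows forward and false rows backward.

Conversely, take a directed cover with $j$ paths and a row containing no end of a path. Each of $z_0,z_r$ needs a junction arc, and only two such arcs can be used. Thus every $z_h$ is traversed forward or backward. The directions of $z_{h-1}$ and $z_h$ agree, since otherwise the entry between them has no available outgoing arc or the exit has no available incoming arc. This defines a truth value, and only exits of true slots can lead to clause vertices. The other rows contain $O(j)$ slots, so we obtain an assignment serving all but $O(j)$ clauses.

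Finally, replace each vertex $v$ by an undirected path $v^-v^0v^+$ and each arc $uv$ by the edge $u^+v^-$. An undirected cover with $j$ paths gives a directed cover with $O(j)$ paths, by isolating the at most $2j$ triples whose middle vertex is an end. The resulting graph $G$ has $n=\Theta(m)$ vertices. It has $\rho(G)=n-1$ if the players' inputs have a common one, and $\rho(G)\le(1-\Omega(1))n$ otherwise. Lemma~\ref{lem:convert} gives the same kind of gap for $\OPT_{12}$.

Each vertex pair is determined by a fixed player's input. A $p$-pass algorithm with $s$ bits therefore gives a protocol with $O(ps)$ bits. By (D), $ps=\Omega(tN)=n^{1+\Omega(1/\log\log n)}$.
\end{proof}

\subsection{Open questions}
\noindent\textbf{The optimal factor.}
In both models, the optimal factor for $(1,2)$-TSP is greater than one and at most $13/12$. We have no example showing that Theorem~\ref{thm:gap} is tight. Theorem~\ref{thm:reduce} holds for any function $R(\Delta,\eps)$, so any better integrality ratio would carry over to both models, with exhaustive postprocessing in the streaming case.

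\medskip\noindent\textbf{Resources and weights.}
Can the same ratios be obtained with space polynomial in $1/\eps$, or with a subquadratic exponent independent of $\eps$? Lemma~\ref{lem:moves} relies on all edges having equal weight. The integrality ratio of local distributions for weighted path cover remains to be determined.

\end{document}
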